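\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\nC}{\mathbb{C}}
\newcommand{\nP}{\mathbb{P}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sQ}{\mathscr{Q}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Res}{Res}
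\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sHom}{\mathscr{H}om}
\DeclareMathOperator{\sExt}{\mathscr{E}xt}

\begin{document}

\title{Normal surfaces of maximal Castelnuovo-Mumford regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the normal surfaces in $\nP^n$, $n\geq 6$, that attain the Eisenbud-Goto bound. In degree greater than $n$ they form an explicit family of smooth rational scrolls, and all other normal surfaces satisfy $\reg X\leq \deg X-\codim X$. The same holds in $\nP^4$ and $\nP^5$ for surfaces not covered by irreducible plane curves of degree at least two. We also prove $\reg X\leq \deg X-2\codim X+4$ for normal surfaces that are not birationally ruled. The singularities are arbitrary.
\end{abstract}

\maketitle

\section{Introduction}

\noindent All varieties are defined over $\nC$. A coherent sheaf $\sF$ on $\nP^n$ is $m$-regular if $H^i(\sF(m-i))=0$ for $i>0$, and the regularity $\reg X$ of a subvariety is the least $m$ for which its ideal sheaf $\sI_X$ is $m$-regular. From now on $X\subset\nP^n$, $n\geq 4$, is a nondegenerate normal surface of degree $d$ and codimension $e=n-2$. Its general hyperplane section $C$ is a smooth curve, whose genus we denote by $g$.

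We call $X$ an \emph{extremal scroll} if $X=\nP(\sE)$ for a rank two bundle on $\nP^1$ with a presentation
\begin{equation}\label{eq:ext}
0\to \sO(-a_1)\oplus\sO(-a_2)\to \sO^{2}\oplus\sO(b_1)\oplus\sO(b_2)\to\sE\to 0,\qquad a_i,b_i\geq 1,
\end{equation}
and the embedding is given by the global sections of the middle term. In this case $d-e+1=a_1+a_2$. Our main result is the following.

\begin{theorem}\label{main}
Let $X\subset\nP^n$ be a nondegenerate normal surface with $d\geq e+3$. If $n=4$ or $5$, assume that $X$ is not covered by irreducible plane curves of degree at least two. Then
$$\reg X\leq d-e,$$
unless $X$ is an extremal scroll, in which case $\reg X=d-e+1$.
\end{theorem}

\noindent In particular no singular surface as in the theorem has regularity $d-e+1$. For $n\geq 6$ the main step is a bound that decreases with the number of adjoint sections.

\begin{theorem}\label{adjoint}
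Every nondegenerate normal surface $X\subset\nP^n$ satisfies $\reg X\leq d-e+1$. If $n\geq 6$ and $h:=h^0(\omega_X(1))\geq 2$, then
$$\reg X\leq d-e+2-\min\{h,\,e-2\}.$$
In particular $\reg X\leq d-2e+4$ if $X$ is not birationally ruled.
\end{theorem}

The inequality $\reg X\leq d-e+1$ was conjectured for all varieties by Eisenbud and Goto \cite{EG}. It is false in general \cite{MP}, even for surfaces \cite{HK}. Lazarsfeld \cite{Laz} proved it for smooth surfaces, after work of Pinkham \cite{Pin}, and Niu \cite{Niu} proved it for normal surfaces with rational, Gorenstein elliptic or log canonical singularities.

More is known for curves. Gruson, Lazarsfeld and Peskine \cite[Theorem 3.1]{GLP} showed that a nondegenerate integral curve of codimension $e\geq2$ and degree $d\geq e+3$ is $(d-e)$-regular unless it is rational and has a $(d-e+1)$-secant line. Noma \cite{Nom02} lowered the bound in terms of the genus, down to $d-2e+2$ for large genus. Theorems \ref{main} and \ref{adjoint} are analogues of these two results. To our knowledge the classification and the refined bound are new even for smooth surfaces; see \cite{KP20} for the classification problem. Extremal scrolls themselves have appeared before. Bertin \cite{Ber} described those with a $(d-e+1)$-secant line, and Brodmann, Lee, Park and Schenzel \cite{BLPS} constructed surfaces of regularity $d-e+1$ with no such line.

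We follow Lazarsfeld's method of generic projection to $\nP^3$, with the duality argument of \cite{Niu}, which is attributed there to Ein. It produces a $0$-regular sheaf $N$ on $\nP^3$ with $c_1(N)=d-e-1$. We add two steps. First, differentiating equations of $X$ with respect to the center of projection removes the need to understand the fibers through singular points. Second, sections of $\omega_X(1)$ give maps $\sO(1)\to N$. We show that up to $e-2$ of them are independent outside a finite set, and dividing by them lowers $c_1(N)$. In $\nP^4$ and $\nP^5$ the rank of $N$ is too small for this, and we project from a point of $X$ instead. Scrolls have no adjoint sections and are treated first, by the method of \cite{GLP}.

Two questions remain open. For the surfaces in $\nP^4$ and $\nP^5$ excluded from Theorem \ref{main} we prove only $\reg X\leq d-e+1$. Also, when $h\geq e-2$ the constant $4$ in $d-2e+4$ cannot be lowered below $2$ (Example \ref{ex:conic}), but we do not know its best value.

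\section{Regularity bounds for scrolls}

\noindent In this section $\pi:X=\nP(\sE)\to B$ is a smooth scroll. Put $U=H^0(\sO_{\nP^n}(1))$ and $M=\ker(U\otimes\sO_B\to\sE)$. The bundle $M$ has rank $e+1$ and degree $-d$, it has no sections, and $M^\vee$ is globally generated. A general hyperplane contains no ruling. Hence $C\cong B$, and $M$ is also the kernel of $U_C\otimes\sO_C\to\sO_C(1)$, where $U_C$ is the space of linear forms on the hyperplane.

The first statement extends a result of \cite{GLP} on curves. This approach to scrolls goes back to \cite{Ber}.

\begin{proposition}\label{glp}
Let $A$ be a line bundle on $B$ with $H^1(\wedge^2M\otimes A)=0$, and let $m=h^0(A)$. Then $H^1(\sI_X(k))=0$ for $k\geq m-1$.
\end{proposition}

\begin{proof}
In $B\times\nP^n$ the surface $X$ is resolved by the Koszul complex of $M\boxtimes\sO(-1)\to\sO$. Twist by $A$ and push forward to $\nP^n$. The map $H^1(M\otimes A)\otimes\sO(-1)\to H^1(A)\otimes\sO$ is surjective with torsion kernel, so both terms vanish. We obtain a presentation
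$$\sO(-1)^r\stackrel{\varphi}{\longrightarrow}\sO^m\longrightarrow\pi^*A\longrightarrow0 .$$
Near a point of $X$ the map $\varphi$ is equivalent to $\mathrm{Id}_{m-1}\oplus(u_1,\dots,u_e,0,\dots,0)$, where the $u_i$ generate $\sI_X$. Its Eagon-Northcott complex $\cdots\to C_1\to C_0\to\sI_X\to0$ is exact off $X$, and $C_i$ is a sum of copies of $\sO(-m-i)$. As $\dim X=2$, chasing cohomology gives $H^1(\sC(k))=0$ for $\sC=\coker(C_1\to C_0)$. It remains to prove $H^2(\sH(k))=0$ for $\sH=\ker(\sC\to\sI_X)$.

By the local form of $\varphi$, the sheaf $\sC$ is locally $\sI_X\oplus\sO_X^{r-m+1-e}$. So $\sH$ is a vector bundle on $X$ and
$$0\to\sH\to\sC|_X\to\sI_X/\sI_X^2\to0$$
is exact. The local form also shows that Cramer's rule induces an isomorphism $\sC|_X\cong\ker(\varphi|_X)\otimes\pi^*A^{-1}$. On a ruling, $\sC(1)$ is therefore a subbundle of a trivial bundle and has degree $1-m$, while $(\sI_X/\sI_X^2)(1)$ has degree $-1$. Hence every summand of $\sH(1)$ on a ruling has degree at least $2-m$. It follows that $R^1\pi_*\sH(k)=0$, and so $H^2(\sH(k))=0$.
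\end{proof}

We shall use the trisecant lemma in the following form.
\begin{itemize}
\item[(T)] If a smooth curve maps birationally onto a nondegenerate curve in $\nP^3$, then the divisors of degree at least $3$ that are pull-backs of lines form a family of dimension at most one.
\end{itemize}
Indeed, in a larger family two points of the divisor would move independently, and the line would be a general secant.

\begin{lemma}\label{bundle}
Suppose that $g\geq1$, $m:=d-e\geq3$ and $(g,d,e)\neq(1,5,2)$. Then a general line bundle $A$ of degree $g-1+m$ has $h^0(A)=m$ and $H^1(\wedge^2M\otimes A)=0$.
\end{lemma}

\begin{proof}
Only the vanishing needs proof. Let $g\geq2$ and suppose it fails. By Serre duality $\wedge^{e-1}M\otimes G$ has a nonzero section for a general line bundle $G$ of degree $g-1+e$. Regard it as an element of $\wedge^{e-1}U_C\otimes H^0(G)$ and contract it with the evaluations at the points of a general effective divisor $D$ of degree $e-2$. The result is a nonzero element of the kernel of
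$$U_C(-D)\otimes H^0(G')\to H^0(\sO_C(1)(-D)\otimes G'),\qquad G'=G(-D).$$
Thus this kernel is nonzero for a fixed general $D$ and a general $G'$ of degree $g+1$. The space $U_C(-D)$ maps $C$ birationally onto a curve in $\nP^3$, and $|G'|$ is a base point free pencil. By the pencil trick there is a nonzero section $\theta$ of $\sO_C(1)(-D)\otimes G'^{-1}$ with $\theta H^0(G')\subset U_C(-D)$. The divisor of $\theta$ is the pull-back of a line and has degree $m+1-g$. As $G'$ varies, these divisors move in a family of dimension at least $g$. By (T) we get $g\leq m+1-g\leq2$, so $g=2$ and $d=e+3$. Then $C$ is linearly normal of degree at least $2g+1$, hence projectively normal. This makes $H^1(\sO_X(j-1))\to H^1(\sO_X(j))$ injective for all $j$, which contradicts $h^1(\sO_X)=2$.

Let $g=1$. Decompose $M^\vee$ into indecomposable, hence semistable, bundles of ranks $r_i$ and degrees $r_i+\epsilon_i$. They are globally generated and nontrivial, so $\epsilon_i\geq1$, and $\sum\epsilon_i=m-1$. A semistable bundle of slope at most $m$ has no sections after twisting by a general line bundle of degree $-m$. It is therefore enough to show
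$$\epsilon_i/r_i+\epsilon_j/r_j\leq m-2\qquad\text{whenever }i\neq j,\text{ or }i=j\text{ and }r_i\geq2 .$$
This is clear if there is a summand with index different from $i$ and $j$. If there is only one summand, the left side is $2(m-1)/(e+1)$, and the inequality holds unless $(e,m)=(2,3)$. If there are two summands and $i\neq j$, say with $r_j\geq2$, it holds unless $r_i=1$ and $\epsilon_j=1$. In that case $M$ has a summand $M'$ of rank $e$ with $\deg M'^\vee=h^0(M'^\vee)=e+1$. So $M'\subset U'\otimes\sO_C$ for a hyperplane $U'\subset U_C$, and $U'$ generates a subsheaf of $\sO_C(1)$ of degree $e+1$. The base divisor of $U'$ then has degree $d-e-1\geq2$. This is impossible, since $U_C$ embeds $C$.
\end{proof}

\begin{theorem}\label{scroll}
Let $X$ be a smooth scroll with $d\geq e+3$. Then $H^1(\sI_X(d-e-1))\neq0$ if and only if $X$ is an extremal scroll.
\end{theorem}

\begin{proof}
Put $k=d-e-1$. If $g\geq1$, the group vanishes by Proposition \ref{glp} and Lemma \ref{bundle}, except possibly for an elliptic quintic scroll in $\nP^4$. There $h^0(\sO_X(2))=15$, and $X$ lies on no quadric because an elliptic quintic in $\nP^3$ lies on none. So the group vanishes again.

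Let $B=\nP^1$. Suppose that $\sF$ is a quotient bundle of $U\otimes\sO$ with $H^0(\sF)=U$ and that $U\otimes\sO\to\sE$ factors through $\sF$. Since $S^kU\to H^0(S^k\sF)$ is onto, we have
$$H^1(\sI_X(k))=H^1(\sK),\qquad\sK=\ker(S^k\sF\to S^k\sE).$$
If $\ker(\sF\to\sE)=\sO(-a_1)\oplus\sO(-a_2)$, there is a Koszul resolution
\begin{equation}\label{eq:kos}
0\to (S^{k-2}\sF)(-a_1-a_2)\to (S^{k-1}\sF)(-a_1)\oplus (S^{k-1}\sF)(-a_2)\to\sK\to0 .
\end{equation}
For an extremal scroll take the middle term of \eqref{eq:ext} as $\sF$, so that $k=a_1+a_2-2$. The projection $\sF\to\sO^2$ shows that $H^1(\sK)$ surjects onto the cokernel of a linear map from a space of dimension $(k-1)(k+1)$ to one of dimension $k^2$. Hence $H^1(\sK)\neq0$.

Conversely, suppose that $H^1(\sI_X(k))\neq0$, and write $M=\bigoplus\sO(-a_i)$ with $a_1\geq\dots\geq a_{e+1}\geq1$. Proposition \ref{glp} with $A=\sO(a_1+a_2-1)$ forces $a_1+a_2=d-e+1$ and $a_3=1$. Note that a quotient $U\to\nC^\nu$ defines a linear space which meets $X$ in the scheme $\nP(\sQ)$, where $\sQ=\coker(M\to\sO^\nu)$. In particular $\sQ$ has length at most one if $\nu=1$.

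Assume $a_2=1$, and take the rank three bundle $\sF=(U\otimes\sO)/\sO(-1)^e$. It has no trivial summand, by the last remark and because $a_1\geq3$. Here $\sK=(S^{a_1-2}\sF)(-a_1)$, so $H^1(\sK)\neq0$ gives $\sF=\sO(1)\oplus\sO(b_1)\oplus\sO(b_2)$ with $b_i\geq1$. Writing $\sO(1)$ as a quotient of $\sO^2$ yields \eqref{eq:ext}.

Assume $a_2\geq2$, and take the rank four bundle $\sF=(U\otimes\sO)/\sO(-1)^{e-1}$. Write $\sF=\sO^\nu\oplus\sF^+$ with $\sF^+$ ample. Then $\nu\leq3$, and we must show $\nu=2$. Since $k-1-a_1=a_2-3\geq-1$, we have $H^1((S^{k-1}\sF^+)(-a_i))=0$ for $i=1,2$. This excludes $\nu=0$.

If $\nu=1$, filter \eqref{eq:kos} by the number $j$ of factors from $\sF^+$. The graded piece of $\sK$ with $j=k-1$ has no $H^1$, as just observed. The other pieces are
$$S^j\sF^+\otimes\coker\bigl(\sO(-a_1-a_2)\to\sO(-a_1)\oplus\sO(-a_2)\bigr),$$
where the map is given by two forms whose common zero scheme has length at most one. Modulo torsion this cokernel is $\sO$ or $\sO(-1)$. So $H^1(\sK)=0$, a contradiction.

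If $\nu=3$, then $\sQ$ has rank one and degree $a_1+a_2\geq4$, and $\nP(\sQ)$ is a divisor of this degree on $X$ which lies in a plane. It consists of a section and of rulings. The section is a smooth rational plane curve, so it has degree at most two. Two rulings, or a double ruling, span a $\nP^3$. Thus the degree is at most three, again a contradiction.
\end{proof}

\begin{example}
Let $Y=S(1,b_1,b_2)$ be a smooth rational normal threefold scroll, with hyperplane class $H$, plane class $F$ and directrix line $\ell$. Every smooth $X\in|H+aF|$ with $a\geq3$ is an extremal scroll, and $a=d-e$. For general $X$ the line $\ell$ is a $(d-e+1)$-secant, as in \cite{Laz}. There are also smooth members containing $\ell$. If $b_1,b_2\geq2$, every trisecant line of such a member is contained in it, because $Y$ is cut out by quadrics and its other lines lie in its planes. So, as \cite{BLPS} already showed, secant lines do not detect maximal regularity for surfaces.
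\end{example}

\section{Regularity bounds from generic projections}

\noindent We begin with the exterior power argument of \cite{Laz}, allowing finitely many singular points.

\begin{lemma}\label{wedge}
Let $N$ be a $0$-regular sheaf on $\nP^3$ with $c_1(N)=c$. Assume that $N$ has local projective dimension at most one and is locally free of rank $\rho\geq2$ outside a finite set. Then $N^\vee$ is $c$-regular, and $\sExt^1(N,\sO)$ is annihilated by a $c$-regular ideal sheaf $\sJ$ of finite colength.
\end{lemma}

\begin{proof}
The sheaf $N$ has a linear resolution \cite[Section 1.8]{PAG}. The tensor powers of this resolution are linear complexes whose higher homology has finite support. So $N^{\otimes i}$ and its summand $\wedge^iN$ are $0$-regular. The map $\wedge^{\rho-1}N\to N^\vee(c)$ is an isomorphism outside a finite set, which gives the first claim. In the same way the image $\sJ(c)$ of $\wedge^\rho N\to\sO(c)$ is $0$-regular. Locally $\sJ$ is generated by the maximal minors of the matrix in a resolution $0\to\sO^b\to\sO^{b+\rho}\to N\to0$. Hence it is the zeroth Fitting ideal of $\sExt^1(N,\sO)$.
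\end{proof}

Let $\Lambda\subset\nP^n$ be a linear space of codimension four. In the \emph{outer case} $\Lambda$ is very general, and we put $X'=X$ and $D=0$. In the \emph{inner case} we assume that $X$ is not covered by lines and take a very general pair $(p,\Lambda)$ with $p\in X\cap\Lambda$. Then $X'$ is the blow-up of $X$ at $p$ and $D$ is the exceptional curve. (Inner projections were applied to regularity questions by Noma \cite{Nom14}.) In both cases the projection from $\Lambda$ induces a finite morphism $f:X'\to\nP^3$.

Choose coordinates $x_0,\dots,x_3,z_1,\dots,z_{e-1}$ such that $\Lambda=\{x_0=\dots=x_3=0\}$, and put $V=\langle z_1,\dots,z_{e-1}\rangle$. In the inner case we arrange that $z_i(p)=0$ for $i\geq2$. On $\nP^3$ let
$$F_j=\bigoplus_{i\leq j}S^iV\otimes\sO(-i),\qquad \sA_j=f_*\sO_{X'}(jD),$$
and let $E_j$ and $Q_j$ be the kernel and cokernel of the natural map $F_j\to\sA_j$. Thus $E_j$ is the sheaf of equations of $X$ of degree at most $j$ in $z$. Since $\sI_X$ has depth at least three along $\Lambda$,
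\begin{equation}\label{eq:lim}
H^1(\nP^n,\sI_X(k))=H^1(\nP^n\setminus\Lambda,\sI_X(k))=\varinjlim_j H^1(\nP^3,E_j(k)).
\end{equation}
We assume throughout this section that
\begin{equation}\label{eq:fin}
Q_j\text{ has finite support for all }j\geq1 .
\end{equation}
Over a general plane of $\nP^3$ the map $f$ is a projection of the curve $C$. Linear forms separate subschemes of length two, so \eqref{eq:fin} holds whenever the fibers of this projection have length at most two. In the outer case this is automatic.

\begin{lemma}\label{dual}
For $j=1,2$ there is an exact sequence
\begin{equation}\label{eq:N}
0\to F_j^\vee(-2)\to N_j\to \bigl(f_*\omega_{X'}(-jD)\bigr)(2)\to0
\end{equation}
in which $N_j$ has local projective dimension at most one, $N_j^\vee=E_j(2)$ and $\sExt^1(N_j,\sO)=Q_j(2)$. In the outer case $c_1(N_j)=d-e-1$ and $N_j$ is $0$-regular. In the inner case $c_1(N_j)=d-e-2$, and $N_j$ is $0$-regular if $H^1(\omega_X(1)\otimes\mathfrak m_p^j)=0$.
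\end{lemma}

\begin{proof}
Let $\sP$ be the complex $F_j\to\sA_j$ in degrees $0$ and $1$. The sheaf $\sA_j$ is Cohen-Macaulay of codimension one. By duality for $f$, the complex $N_j:=R\sHom(\sP,\sO(-2))$ is therefore a sheaf and fits into \eqref{eq:N}. Biduality gives the local assertions. We have $c_1(F_j^\vee(-2))=-e-1$, and the last term of \eqref{eq:N} contributes $d$ in the outer case and $d-1$ in the inner case.

The group $H^3(N_j(-3))$ is dual to $H^0(E_j(1))$, which vanishes because $X$ is nondegenerate. The group $H^2(N_j(-2))$ is dual to the cokernel of $H^0(F_j)\to H^0(\sO_{X'}(jD))=\nC$, which is zero. Finally, $H^1(N_j(-1))$ injects into $H^1(\omega_X(1)\otimes\mathfrak m_p^j)$ in the inner case and into $H^1(\omega_X(1))$ in the outer case. The last group vanishes by Mumford's theorem \cite{Mum} that $H^1(\sO_X(-i))=0$ for $i>0$ on a normal surface.
\end{proof}

Put $K_j=E_j/E_{j-1}\subset S^jV\otimes\sO(-j)$. For $e=2$ these are sheaf versions of Green's partial elimination ideals \cite{Gre}. The next proof rests on an infinitesimal form of the Borel-fixedness of generic initial ideals.

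\begin{proposition}\label{deriv}
If $H^1(E_1(k))=H^1(K_2(k))=0$, then $H^1(\sI_X(k))=0$.
\end{proposition}

\begin{proof}
By \eqref{eq:lim} it suffices to show that $H^1(K_j(k))=0$ implies $H^1(K_{j+1}(k))=0$ for $j\geq2$. Let $K_j'$ be the kernel of $S^jV\otimes\sO(-j)\to\sA_j/\sA_{j-1}$. In the outer case it is the whole sheaf. In the inner case it consists of the forms whose coefficient of $z_1^j$ vanishes on the line $f(D)$. In both cases $H^1(K_j'(k))=0$, and $G_j=K_j'/K_j\subset Q_{j-1}$ has finite support. So $H^1(K_j(k))$ is the cokernel of $H^0(K_j'(k))\to H^0(G_j(k))$.

Choose the coordinates $x_i$ so that $G_j$ and $G_{j+1}$ are supported in $\Omega=\{x_1\neq0\}$ and, in the inner case, $f(D)=\{x_2=x_3=0\}$. The operators $\theta_i=z_i\,\partial/\partial x_0$ map $\Gamma(\Omega,K_j'(k))$ to $\Gamma(\Omega,K_{j+1}'(k))$, and they preserve global sections. Their images span the target: integrate each monomial with respect to $x_0$, using $\theta_1$ whenever the monomial involves $z_1$. It is thus enough to prove that $\theta_i$ maps $\Gamma(\Omega,K_j(k))$ into $\Gamma(\Omega,K_{j+1}(k))$.

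The substitution $x_0\mapsto x_0+\varepsilon z_i$ defines a tangent vector to the smooth variety parametrizing our centers. In the inner case this holds because $p$ stays in the center if $i\geq2$, while for $i=1$ it moves in the tangent direction of $X$ given by $(1:0:0:0)\in f(D)$. Take an analytic arc of centers $\Lambda_\varepsilon=\{x^\varepsilon=0\}$ with this tangent vector, where $x^\varepsilon-x$ is linear in $z$. A form $\Phi\in I_X$ of degree $m\geq j$ has degree at most $j$ in $z$ exactly when it lies in $I_\Lambda^{m-j}$. Since the center is very general, the dimension of $(I_X\cap I_{\Lambda_\varepsilon}^{m-j})_m$ is constant near $\varepsilon=0$. So such a form extends to a family $\Phi_\varepsilon(x^\varepsilon,z)\in I_X$, where $\Phi_\varepsilon$ has degree at most $j$ in $z$. The derivative at $\varepsilon=0$ lies in $I_X$, and it equals $\theta_i\Phi$ modulo terms of degree at most $j$ in $z$. This is the required inclusion.
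\end{proof}

In the outer case \eqref{eq:N} gives $H^0(N_1(-1))=H^0(\omega_X(1))$. So a subspace $\Sigma\subset H^0(\omega_X(1))$ defines a map $\Sigma\otimes\sO(1)\to N_1$.

\begin{proposition}\label{cut}
The surface $X$ is $(d-e+1)$-regular. Suppose moreover that, in the outer case, $\Sigma\otimes\sO(1)\to N_1$ is injective on fibers outside a finite set, and that $1\leq a:=\dim\Sigma\leq e-2$. Then $X$ is $(d-e+2-a)$-regular.
\end{proposition}

\begin{proof}
Put $c=d-e-1$. For the first claim take $a=0$ and $k=c+1$, and for the second take $k=c-a+2$. The cokernel $N$ of $\sO(1)^a\to N_1$ satisfies the hypotheses of Lemma \ref{wedge}, with rank $e-a$ and $c_1(N)=c-a$. Let $\sJ$ be the resulting $(c-a)$-regular ideal. Dualizing gives
$$0\to N^\vee(-2)\to E_1\to\sO(-3)^a\to\sExt^1(N,\sO)(-2)\to Q_1\to0 .$$
The sheaf $N^\vee(-2)$ is $(c-a+2)$-regular, and the image of $E_1$ contains $\sJ(-3)^a$ with finite colength. Hence $E_1$ is $(k+1)$-regular. Next, $\sJ$ annihilates $Q_1$, so $K_2$ contains $S^2V\otimes\sJ(-2)$ with finite colength. Hence $H^1(K_2(k))=0$, and Proposition \ref{deriv} gives $H^1(\sI_X(k))=0$. Finally $F_1/E_1$ is $k$-regular and has finite colength in $f_*\sO_X$, so $\sO_X$ is $k$-regular. Therefore $X$ is $(k+1)$-regular.
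\end{proof}

\section{Regularity bounds for normal surfaces}

\noindent Suppose for a moment that $X$ is covered by lines. Then it is the birational image of a $\nP^1$-bundle whose fibers map to lines. If this morphism is finite, it is an isomorphism and $X$ is a smooth scroll. Otherwise $X$ is a cone, and by normality it is arithmetically Cohen-Macaulay. So our main concern is with surfaces not covered by lines.

We first verify the hypothesis of Proposition \ref{cut}, working in the outer case. Let $\Pi=\{x=0\}$ be the general hyperplane containing $C$. A section $\sigma$ of $\omega_X(1)$ gives a form $\sigma_C=\Res(\sigma/x)\in H^0(\omega_C)$. Let $P=\{r=0\}$ be a hyperplane of $\Pi$ meeting $C$ transversally in $\Gamma=\{p_1,\dots,p_d\}$. We represent the $p_i$ by vectors and put
$$\Rel(\Gamma)=\Bigl\{\mu\in\nC^\Gamma\ \Big|\ \sum\mu_ip_i=0\Bigr\}.$$
Define $\sigma_i$ by $\Res_{p_i}(v\sigma_C/r)=\sigma_iv(p_i)$ for linear forms $v$. By the residue theorem $\sigma_\Gamma=(\sigma_i)$ lies in $\Rel(\Gamma)$. Linear forms act on $\nC^\Gamma$ by pointwise multiplication. By a \emph{flag} we mean a pair $\Lambda\subset L$ of linear spaces of dimensions $e-2$ and $e-1$. For a flag in $P$, with equations $L=\{s=0\}$ and $\Lambda=\{s=t=0\}$, we consider the condition
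\begin{equation}\label{eq:bad}
t\,\sigma_\Gamma\in s\cdot\Rel(\Gamma).
\end{equation}
It does not depend on the choice of $s$ and $t$.

\begin{lemma}\label{rel}
Let $\Lambda\subset L$ be a flag in $P$, where $\Lambda$ is the center of projection, and let $y\in\nP^3$ be the image of $L$. If $N_1$ is locally free at $y$ and $\sigma\in H^0(N_1(-1))$ vanishes at $y$, then \eqref{eq:bad} holds.
\end{lemma}

\begin{proof}
Let $\ell\subset\nP^3$ be the image of $P$. Its two equations form a regular sequence on $\sO_X$, so the construction of $N_1$ commutes with restriction to $\ell$. By duality on $\ell$, the space $H^0(N_1(-1)|_\ell)$ is dual to the cokernel of $H^0(\sO_P(1))\to H^0(\sO_\Gamma(1))$. Thus \eqref{eq:N} identifies it with $\Rel(\Gamma)\subset H^0(\omega_X(1)|_\Gamma)=\nC^\Gamma$. If $\sigma$ vanishes at $y$, then $(t/s)\sigma|_\ell$ is again a section, and this gives \eqref{eq:bad}.
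\end{proof}

\begin{lemma}\label{points}
Suppose that $\Gamma$ is in linear general position in $P\cong\nP^e$ and that $\sigma_\Gamma\neq0$. Then the flags in $P$ satisfying \eqref{eq:bad} form a set of dimension at most $e-1$.
\end{lemma}

\begin{proof}
For $s\neq0$ let $\kappa(s)$ be the dimension of the kernel of
$$H^0(\sO_P(1))\oplus\Rel(\Gamma)\to\nC^\Gamma,\qquad(t,\mu)\mapsto t\sigma_\Gamma-s\mu .$$
The points of $\Gamma$ on a hyperplane are independent, so an element of the kernel is determined by $t$. The kernel contains $(s,\sigma_\Gamma)$. Hence if $\kappa(s)=j+1$, the flags in question with $L=\{s=0\}$ form a $\nP^{j-1}$.

Let $1\leq j\leq e$. The support of $\sigma_\Gamma$ has at least $e+2$ points; choose $e-j+1$ of them. If $s$ vanishes at these points, then so does $t$ for every $(t,\mu)$ in the kernel, and $\kappa(s)\leq j$. So the closed subset $\{\kappa\geq j+1\}$ of the dual projective space misses a linear space of dimension $j-1$. Its dimension is therefore at most $e-j$, and the lemma follows.
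\end{proof}

For a point $o\in\Pi$, let $\gamma:C\to B$ be the map to the normalization of the projection of $C$ from $o$. Fix a general linear form $w$ vanishing at $o$. For a linear form $t$ put
$$T_{o,t}(\sigma)=\Tr_\gamma\bigl((t/w)\,\sigma_C\bigr),$$
a rational differential on $B$.

\begin{lemma}\label{trace}
Suppose that $n\geq6$ and that $X$ is not covered by lines. Let $\Sigma\subset H^0(\omega_X(1))$ be a general subspace of dimension at most $e-2$, and let $\Pi$ be general. Then for every $o\in\Pi$ there is a $t$ such that $T_{o,t}$ is injective on $\Sigma$.
\end{lemma}

\begin{proof}
The curve $C$ passes through $n$ general points of $X$, so $\sigma\mapsto\sigma_C$ is injective on $\Sigma$. This settles the case in which $\gamma$ is birational.

We locate the remaining centers by an argument going back to B.~Segre. Consider an irreducible family of pairs $(o,\Pi)$ with $\deg\gamma\geq2$ which dominates the space of hyperplanes, and let $O$ be the closure of the set of its points $o$. Then $\dim O\geq1$. Also $\dim O\leq5<n$, because $O$ lies in the secant variety of $X$. So a general $o\in O$ occurs with infinitely many $\Pi$, and the projection of $X$ from $o$ is generically finite of degree at least two. For general $p\in X$ the line $\overline{op}$ thus contains another smooth point $p'$ of $X$, and the embedded tangent planes satisfy $\langle o,T_p\rangle=\langle o,T_{p'}\rangle$. Write $p'=p+\lambda o$ with $\lambda\neq 0$, and differentiate as $o$ moves in $O$ with $p$ fixed. We find that a tangent line $\ell_0$ to $O$ at $o$ lies in $\langle o,T_p\rangle$. So $\ell_0$ meets the general tangent plane of $X$, and the projection from $\ell_0$ maps $X$ onto a nondegenerate curve in $\nP^e$.

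There is at most one line with this property. Indeed, a component of a general fiber spans a plane containing $\ell_0$. The projection from a second such line must contract this plane curve, because $e>2$. So the second line lies in all these planes and equals $\ell_0$. It follows that $O=\ell_0$.

It remains to treat $o=\ell_0\cap\Pi$, and it is enough to find $t$ such that $T_{o,t}$ has rank at least $e-2$ on $H^0(\omega_X(1))$. Now $B$ is the normalization of the projection of $X$ from $\ell_0$. Let $\sL$ be its hyperplane bundle, of degree at least $e$, and let $z$ be a linear form with $z(o)\neq0$. The cone over $X$ with vertex $\ell_0$ is resolved by $Y=\nP(\sO x\oplus\sO z\oplus\sL)\to B$. The strict transform $\widetilde X$ of $X$ is defined by a section $\Phi$ of $\sO_Y(\delta)\otimes\beta$, where $\delta\geq2$ and $\beta$ is a line bundle on $B$. The coefficient $\Phi_0\in H^0(\beta)$ of $z^\delta$ is nonzero, because $o$ is general on $\ell_0$. We have
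$$\omega_Y(\widetilde X)\otimes\sO_Y(1)=\sO_Y(\delta-2)\otimes\omega_B\otimes\sL\otimes\beta .$$
So for $\alpha\in H^0(\omega_B\otimes\sL)$ the product $z^{\delta-2}\Phi_0\alpha$ gives a section of $\omega_{\widetilde X}(1)$. The map $\widetilde X\to X$ is an isomorphism over the complement of a finite set, so we obtain a section $\sigma$ of $\omega_X(1)$. In the chart $w=1$ we have $\sigma_C=\pm z^{\delta-2}\Phi_0\alpha/\Phi_z$, where $\Phi_z=\partial\Phi/\partial z$. The sum of $z^{\delta-1}/\Phi_z$ over the roots of $\Phi|_{x=0}$ is $1/\Phi_0$. Hence $T_{o,z}(\sigma)=\pm\alpha$. Since $h^0(\omega_B\otimes\sL)\geq e-1$, we are done.
\end{proof}

\begin{proposition}\label{indep}
Suppose that $n\geq6$ and that $X$ is not covered by lines. Let $\Sigma\subset H^0(\omega_X(1))$ be a general subspace of dimension $a$, where $1\leq a\leq e-2$. Then for very general $\Lambda$ the map $\Sigma\otimes\sO(1)\to N_1$ is injective on fibers outside a finite set.
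\end{proposition}

\begin{proof}
Call a flag in $\Pi$ \emph{bad} if, for every hyperplane $P\supset L$ of $\Pi$ transversal to $C$, some nonzero $\sigma\in\Sigma$ satisfies \eqref{eq:bad}. This is a constructible condition. We claim that bad flags have codimension at least three among the flags in $\Pi$. Granting this, a general $\Lambda\subset\Pi$ belongs to no bad flag. By Lemma \ref{rel} the degeneracy locus of $\Sigma\otimes\sO(1)\to N_1$ then misses a general plane of $\nP^3$, so it is finite.

Suppose that $Z$ is an irreducible locally closed set of bad flags of codimension at most two. For general $P$, the set $\Gamma$ is in linear general position and contains $e+1$ general points of $X$, so $\sigma\mapsto\sigma_\Gamma$ is injective on $\Sigma$. By Lemma \ref{points}, the bad flags in $P$ have dimension at most $(a-1)+(e-1)\leq2e-4$, whereas all flags in $P$ have dimension $2e-1$. Consequently a general $P$ contains no flag of $Z$.

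Regard the spaces $L$ occurring in $Z$ as lines in the dual space of $\Pi$. They form a family of dimension at least $2e-2$, and we have just seen that they sweep out a variety of dimension at most $e$. Two general points of this variety are then joined by a line of the family, so the variety is a hyperplane. In other words, there is a point $o\in\Pi$ such that $Z$ is dense in the set of flags with $o\in L$.

Choose $t$ as in Lemma \ref{trace}, and let $P$ be a general hyperplane of $\Pi$ through $o$. It is transversal to $C$, and $\Gamma\setminus\{o\}$ projects from $o$ onto a set $\Gamma'$ in linear general position in $\nP^{e-1}$. Normalize the points of $\Gamma\setminus\{o\}$ by $w=1$, and let $\tau:\nC^\Gamma\to\nC^{\Gamma'}$ be summation over the fibers, omitting $o$. Then $\tau$ maps $\Rel(\Gamma)$ to $\Rel(\Gamma')$ and commutes with linear forms $s$ vanishing at $o$. Up to nonzero factors, $\tau(t\sigma_\Gamma)$ is the vector of values of $T_{o,t}(\sigma)$ on $\Gamma'$. Consider
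\begin{equation}\label{eq:tau}
\Sigma\oplus\Rel(\Gamma')\to\nC^{\Gamma'},\qquad(\sigma,\mu)\mapsto\tau(t\sigma_\Gamma)-s\mu .
\end{equation}
The set $\Gamma'$ contains $e-1$ general points of $B$. Let $s$ define their span. If $(\sigma,\mu)$ is in the kernel, then $T_{o,t}(\sigma)$ vanishes at these points, so $\sigma=0$. Then $\mu$ is supported on independent points, so $\mu=0$. Thus \eqref{eq:tau} is injective for this pair $(s,t)$, and hence for general $t$ and general $s$ vanishing at $o$. But such a general pair defines a bad flag, and applying $\tau$ to \eqref{eq:bad} gives a nonzero element of the kernel. This contradiction proves the claim.
\end{proof}

Let $\nu:S\to X$ be the minimal resolution and $H$ the pull-back of the hyperplane class. Put $q=h^1(\sO_X)$ and $p_g=h^0(\omega_X)$. From $0\to\omega_X\to\omega_X(1)\to\omega_C\to0$ we get
$$h=h^0(\omega_X(1))=g-q+p_g .$$

\begin{proof}[Proof of Theorem \ref{adjoint}]
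The first bound is in Proposition \ref{cut}. If $X$ is not covered by lines, the second follows from Propositions \ref{cut} and \ref{indep} with $a=\min\{h,e-2\}$. A smooth scroll has $h=0$. A cone is arithmetically Cohen-Macaulay, so its regularity is that of $d$ points in linear general position in $\nP^e$, which is at most $\lceil(d-1)/e\rceil+1$. For $d\geq2e+2$ this is at most $d-2e+2$. For $d\leq2e+1$ the cone is $3$-regular, so $h=g=d-e-1$, and the asserted bound is at least $3$.

For the last statement we may assume $e\geq4$, and it suffices to show $h\geq e-2$. If $p_g>0$, then $h\geq n+1$. Otherwise $q\leq1$, since $\chi(\sO_S)\geq0$. Moreover $K_S\cdot H\geq0$ gives $d\leq2g-2$, and Clifford's theorem gives $d\geq2e+2$. Hence $h\geq g-1\geq e+1$.
\end{proof}

For Theorem \ref{main} we still have to treat surfaces with few adjoint sections and surfaces of small codimension.

\begin{lemma}\label{adj}
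Suppose that $d\geq5$ and that $X$ is not covered by lines. Then either $g=1$ and $q=0$, or $h\geq2$. In the second case the map defined by $H^0(\omega_X(1))$ is generically finite, unless $X$ is covered by conics.
\end{lemma}

\begin{proof}
This is clear if $p_g>0$, so let $p_g=0$. Suppose that $q=0$, so that $H^0(\omega_X(1))=H^0(\omega_C)$. If $g=0$, then $h^0(\sO_X(1))=d+2$, so $X$ is a projection of a surface of minimal degree and is covered by lines. If $g\geq2$, the adjoint map restricts to the canonical map of $C$, which has degree at most two. If the image of $X$ is a curve, the fibers therefore have degree at most two.

Suppose that $q>0$. As $p_g(S)=0$, the Albanese map of $S$ is a fibration over a curve $B$ of genus $h^1(\sO_S)\geq1$. The Albanese morphism of the normal variety $X$ is nonconstant, and its pull-back to $S$ factors through a finite map from $B$. Hence $S\to B$ factors through $X$, and $H^1(\sO_X)=H^1(\sO_S)$. Since $H^2(\sO_X)=0$, the Leray sequence shows that $X$ has rational singularities.

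By Reider's theorem \cite{Rei}, which applies since $H$ is nef and $H^2\geq5$, a base point of $|K_S+H|$ gives an effective divisor $\Delta$ with $(H\cdot\Delta,\Delta^2)=(0,-1)$ or $(1,0)$. In the first case $\Delta$ is exceptional, so $p_a(\Delta)\leq0$ and $K_S\cdot\Delta\geq0$. This forces $\Delta^2\leq-2$, a contradiction. In the second case $\Delta$ is the strict transform of a line plus exceptional curves. Its components are rational and lie in fibers of $S\to B$. By Zariski's lemma $m\Delta$ is a fiber $F$, where $m=H\cdot F$. We have $R^1\nu_*\sO_\Delta=0$, and $\sO_X\to\nu_*\sO_\Delta$ agrees outside a finite set with restriction to the line. So $H^1(\sO_\Delta)=0$ and $K_S\cdot\Delta\leq-2$. As $K_S\cdot F\geq-2$, we get $m=1$, and $X$ is covered by lines.

Thus $|K_S+H|$ is base point free. It is not trivial, since otherwise $H^1(\sO_S)=0$ by Kawamata-Viehweg vanishing. So $h\geq2$. If it maps $S$ to a curve, a component $F$ of a general fiber has $F^2=0$ and $K_S\cdot F=-H\cdot F<0$. Then $F$ is a conic.
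\end{proof}

The next lemma uses a linear presentation of the deficiency module, as in \cite{KP05} and \cite{BLPS}.

\begin{lemma}\label{dp}
If $g=1$, $q=0$ and $d\geq e+3$, then $H^1(\sI_X(d-e-1))=0$.
\end{lemma}

\begin{proof}
Here $H^1(\sO_X(j))=0$ for all $j$, and $h^0(\sO_X(1))=d+1$. The sheaf $\omega_X(1)$ has a section and has degree zero on $C$, so $\omega_X=\sO_X(-1)$. Hence $A=\bigoplus H^0(\sO_X(j))$ is a self-dual Cohen-Macaulay module over the coordinate ring $R$ of $\nP^n$, and its graded Betti numbers satisfy $\beta_{i,j}=\beta_{e-i,e+2-j}$. By nondegeneracy $\beta_{i,j}=0$ if $i\geq1$ and $j\leq i$. So $A$ has generators in degrees at most one and relations in degree two. The finite length module $A/(R\cdot1)=\bigoplus H^1(\sI_X(j))$ is thus the cokernel of a map $R(-2)^b\to R(-1)^{d-e-2}$. The associated map of sheaves is onto, and its kernel is $(d-e)$-regular by the Buchsbaum-Rim complex. So the module vanishes in degree $d-e-1$.
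\end{proof}

\begin{proposition}\label{low}
Suppose that $n\leq5$, $d\geq5$ and $h\geq2$, and that $X$ is not covered by lines or other plane curves. Then $H^1(\sI_X(d-e-1))=0$.
\end{proposition}

\begin{proof}
A surface on a smooth quadric threefold is a complete intersection, so we may assume that $X$ lies on no such quadric. We claim that only finitely many lines meet $C$ in length at least four. Suppose not. A general tangent line of $C$ meets $C$ in length two \cite{Kaj}, so infinitely many lines contain four distinct points of $C$. Varying $\Pi$, we obtain an irreducible three-dimensional family of lines, each containing four distinct points of $X$. These points cannot all stay on a curve, so the variety $Y$ swept out by the lines contains $X$.

We have $\dim Y=3$, by the focal argument behind \cite{Ran}. Namely, on a general line $\ell$ of the family the characteristic map $\sO_\ell^3\to N_{\ell/\nP^n}=\sO_\ell(1)^{n-1}$ has rank at most two at four points, so its $3\times3$ minors vanish identically. By a theorem of B.~Segre (see \cite{Rog}), a nonlinear threefold covered by a three-dimensional family of lines is a smooth quadric or is swept out by planes containing these lines. In the second case the planes meet $X$ in curves which cover $X$. Both cases are excluded, and the claim follows.

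Now use the inner projection of Section 3. By the claim, the fibers of the birational projection of $C$ from the general point $p$ have length at most two. If $n=5$, this remains true after a further general projection to the plane, by (T). So \eqref{eq:fin} holds. By Lemma \ref{adj} the sections of $\omega_X(1)$ generate first order jets at $p$, so $H^1(\omega_X(1)\otimes\mathfrak m_p^j)=0$ for $j=1,2$. By Lemmas \ref{dual} and \ref{wedge}, both $E_1$ and $E_2$ are $(d-e)$-regular. Hence so is $K_2$, and Proposition \ref{deriv} applies with $k=d-e-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
An extremal scroll has regularity $d-e+1$ by Theorems \ref{scroll} and \ref{adjoint}. Suppose that $X$ is not an extremal scroll. We first check that $H^1(\sI_X(d-e-1))=0$. For a smooth scroll this is Theorem \ref{scroll}, and for a cone it is clear. Otherwise Lemmas \ref{adj} and \ref{dp} reduce us to the case $h\geq2$. Then Theorem \ref{adjoint} applies if $n\geq6$, and Proposition \ref{low} applies if $n\leq5$.

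It remains to show that $\sO_X$ is $(d-e-1)$-regular. If $g\geq1$, then $C$ is $(d-e)$-regular by \cite[Theorem 3.1]{GLP}. The hyperplane sequence and Serre vanishing then give $H^2(\sI_X(d-e-2))=H^3(\sI_X(d-e-3))=0$, as required. If $g=0$, then $h=0$, so $X$ is covered by lines by Lemma \ref{adj}. A normal cone with $g=0$ has $d=e+1$. So $X$ is a smooth rational scroll, and $\sO_X$ is $1$-regular.
\end{proof}

\end{document}
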